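# The K-theory ring spectrum determines a number ring

Claude

*Autonomous unpublished manuscript*

**Abstract.** Non-isomorphic number fields can have rings of integers with isomorphic K-groups in every degree, and even with equivalent K-theory spectra. We prove that K-theory becomes a complete invariant once its multiplication is remembered: the commutative ring spectrum $K(\mathcal O_F)$ determines $F$. The same holds for all rings of $S$-integers, including number fields themselves. We also prove a rigidity theorem for maps that need not be equivalences. The method comes from the study of strict units in K-theory by Carmeli and Luecke.

## 1. Introduction

A *number ring* is a ring $A=\mathcal O_{F,S}$, where $F$ is a number field and $S$ is an arbitrary set of finite primes. The extreme cases are $A=\mathcal O_F$ and $A=F$. "Ring spectrum" always means $\mathbb E_\infty$-ring spectrum. We study the reconstruction problem: does the algebraic K-theory of $A$ determine $A$?

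### Previous results

*K-groups do not suffice.* Komatsu showed that for arithmetically equivalent fields the groups $K_n(\mathcal O_F)$ have the same $p$-primary torsion for almost all $p$ (see [Ko]). Komiya [Ko] recently produced infinitely many pairs of non-isomorphic fields with $K_n(\mathcal O_F)\cong K_n(\mathcal O_{F'})$ for all $n$. Related constructions appear in [Pr, Ph].

*The positive results concern fields of transcendence degree at least two.* Cadoret and Pirutka [CP, Question 1] ask whether a field is determined by its Milnor K-ring. After work of Bogomolov–Tschinkel [BT] and [CP], Topaz [To] proved this for finitely generated fields of absolute transcendence degree at least 2. These proofs rest on algebraic dependence and do not apply to number fields or their rings of integers.

*The Galois-theoretic results allow ramification at infinitely many primes.* This is so for the Neukirch–Uchida theorem and for its refinements by Shimizu [Sh] and Karshon–Shusterman [KS]. The étale fundamental group of $\mathcal O_F$ does not determine $F$: it is trivial for both $\mathbb Z$ and $\mathbb Z[i]$.

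I know of no earlier theorem that recovers an arbitrary number field from its algebraic K-theory.

### New results

**Theorem A.** *Let $A$ and $A'$ be number rings. If $K(A)\simeq K(A')$ as ring spectra, then $A\cong A'$.*

Recall that $K_1(A)=A^\times$, by Bass–Milnor–Serre. For an abelian group $\Gamma$ we put $\Gamma_{\mathbb Q}=\Gamma\otimes\mathbb Q$, written additively.

Let $F_0\subset F$ be the smallest subfield containing a power of every element of $A^\times$. It has the same unit rank as $F$. Dirichlet's theorem therefore gives $F_0=F$, with one exception: if $F$ is a CM field and no prime of $S$ is split over the maximal real subfield $F^+$, then $F_0=F^+$. Objects attached to $A'=\mathcal O_{F',S'}$ carry a prime.

**Theorem B.** *Let $\Phi\colon K(A)\to K(A')$ be a map of ring spectra. Suppose that the induced map $\phi\colon A^\times\to A'^\times$ has image of rank at least 3.*

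1. *There are a unique field embedding $\sigma\colon F_0\to F'$ and a unique $k\in\mathbb Q^\times$ such that $\phi=k\sigma$ on $A^\times_{\mathbb Q}$.*
2. *If $\Phi$ is an equivalence, then $k=\pm1$, and $\sigma$ extends to an isomorphism $F\to F'$ carrying $A$ onto $A'$.*

The sign $-1$ does occur, through duality of projective modules. The next statement shows that Theorem A needs the multiplication.

**Proposition C.** *There are non-isomorphic number fields $F,F'$ with $K(\mathcal O_F)\simeq K(\mathcal O_{F'})$ as $K(\mathbb Z)$-module spectra.*

Our proofs use the $\mathbb E_\infty$-structure. We make no claim about the graded ring $K_*(A)$ or the Milnor K-ring alone.

### Method

Carmeli and Luecke [CL] compute the strict units of $K(\mathbb Z)$ by combining three tools: the map $\mathrm{pic}\to gl_1K$, the Lichtenbaum–Quillen theorem, and Rezk's logarithm on the $T(1)$-localization. Their argument shows, for any number ring, that each class in $\pi_1$ of $T(1)$-local K-theory is strict in exactly one way (§3).

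A strict class has Thom spectra, and these turn out to be the K-theories of its Kummer covers (§4). Hence every map of ring spectra extends to Kummer covers. The behaviour of Brauer classes in Kummer towers then detects individual primes (§5). Finally, a transcendence theorem turns this $p$-adic information into a field embedding (§§6–7).

The use of Brauer groups to detect primes goes back to Neukirch. For related work on strict units and chromatic Kummer theory, see [Ra] and [BCSY, §4.3].

## 2. Standard facts

In §§2–5 we fix an odd prime $p$. Write $R(-)=L_{T(1)}K(-)$, and put
$$D=A[1/p],\qquad T=S\cup\{v\mid p\},\qquad R=R(D).$$
The localization sequence and Quillen's computation for finite fields give $R(A)\simeq R$. Let $q_v$ be the order of the residue field at $v$. Let $\log$ be the $p$-adic logarithm with $\log p=0$. On $p$-adic units its kernel consists of the roots of unity.

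**(F1) Lichtenbaum–Quillen.** The map $K(D)^\wedge_p\to R$ is an isomorphism on $\pi_i$ for $i\ge1$ ([RØ]; see also [We, Ch. VI]). Thus
$$\pi_1R=U:=\varprojlim_m D^\times/(D^\times)^{p^m}.$$
We write $U$ additively. If $S$ is finite, then by Quillen and Borel $\pi_2R$ is finite and $\pi_3R$ is finitely generated over $\mathbb Z_p$.

**(F2) Brauer classes.** Thomason's multiplicative spectral sequence $H^s_{\text{ét}}(D,\mathbb Z_p(t))\Rightarrow\pi_{2t-s}R$ [Th] is concentrated in $s\le2$. It gives a natural exact sequence
$$0\to H^2(D,\mathbb Z_p(1))\to\pi_0R\to\mathbb Z_p\to0,$$
whose first term is the nilradical of $\pi_0R$. Since $\operatorname{Pic}(D)$ is finite, the quotient of this term by its torsion is the Tate module $M:=T_p\operatorname{Br}(D)$. By class field theory, the local invariants $b_v=\operatorname{inv}_v(b)$ identify
$$M=\Big\{(b_v)\in\prod_{v\in T}\mathbb Z_p:\ b_v\to0,\ \sum_v b_v=0\Big\}.$$

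So $M$ is a submodule of $\pi_0R/\mathrm{tors}$ with torsion-free quotient. Any map of ring spectra $R\to R'$ induces a $\mathbb Z_p$-linear map $M\to M'$.

The same description applies to each factor of a finite étale $D$-algebra. Restriction to such an algebra multiplies local invariants by local degrees.

**(F3) A product.** Let $\zeta$ generate $\pi_{-1}L_{T(1)}\mathbb S\cong\mathbb Z_p$. There is $\kappa\in\mathbb Q_p^\times$, independent of $D$, such that for $x\in D^\times$ the product $\zeta x$ defines an element of $M$ with
$$\operatorname{inv}_v(\zeta x)=\kappa\lambda_v(x),\qquad
\lambda_v(x)=\begin{cases}\log N_{F_v/\mathbb Q_p}(x),&v\mid p,\\ -\operatorname{ord}_v(x)\log q_v,&v\nmid p.\end{cases}$$

To see this, note that the image of $\zeta$ in $\pi_{-1}R(\mathbb Z)=H^1(\mathbb Z[1/p],\mathbb Z_p)$ is a multiple $\chi$ of the logarithm of the cyclotomic character. It is nonzero, because $L_{T(1)}\mathbb S\to R(\mathbb F_\ell)$ is an equivalence when $\ell$ topologically generates $\mathbb Z_p^\times$. Up to a universal sign, $\zeta x$ is the cup product of $\chi$ with the Kummer class of $x$. The formula is then local reciprocity.

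**(F4) The $p$-adic six exponentials theorem** (Lang, Serre [Se]). Let $\mathcal L\subset\overline{\mathbb Q}_p$ be the $\mathbb Q$-vector space of logarithms of algebraic numbers that are $p$-adic units. Suppose that $y_1,y_2,y_3\in\mathcal L$ are $\mathbb Q$-linearly independent, and that $\gamma\in\overline{\mathbb Q}_p$ satisfies $\gamma y_j\in\mathcal L$ for all $j$. Then $\gamma\in\mathbb Q$.

## 3. Classes in degree one are uniquely strict

We identify abelian groups with their Eilenberg–Mac Lane spectra. Since K-theory is lax symmetric monoidal, it sends $D$-linear stable categories to $K(D)$-modules. On automorphisms of the unit object this gives a map $\mathrm{pic}(D)\to gl_1K(D)$. Let
$$j\colon\Sigma D^\times\to\mathrm{pic}(D)\to gl_1K(D)\to gl_1R$$
be the composite. On $\pi_1$ it is the canonical map $D^\times\to U$.

For a $T(1)$-local ring spectrum $E$, Rezk [Re] constructs a natural map of spectra $\ell\colon gl_1E\to E$. We use the following result.

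> **[CL, §3.1].** The fibre $P$ of $\ell$ has $\pi_iP=0$ for $i\ge3$, and $\pi_2P$ is torsion-free.

**Proposition 3.1.** *The forgetful map $[\Sigma\mathbb Z,gl_1R]\to\pi_1R=U$ is an isomorphism.*

*Proof.* We first show that $\tau_{\ge2}\ell\colon\tau_{\ge2}gl_1R\to\tau_{\ge2}R$ is an equivalence.

Suppose that $S$ is finite, and let $\ell_i$ be the endomorphism of $\pi_iR$ induced by $\ell$. By the quoted result, $\ell_i$ is bijective for $i\geq4$ and injective for $i=3$. By (F1), both $\operatorname{coker}\ell_3$ and $\ker\ell_2$ are then finite. In the exact sequence
$$0\to\operatorname{coker}\ell_3\to\pi_2P\to\ker\ell_2\to0$$
the middle term is finite and torsion-free, so all three terms vanish. Thus $\ell_3$ is bijective. So is $\ell_2$, being an injective endomorphism of a finite group.

For general $S$, write $D=\operatorname{colim}D_i$, where each $D_i$ contains $1/p$ and has finitely many inverted primes. The map $\operatorname{colim}R(D_i)\to R$ is a mod $p$ equivalence. It is also an isomorphism on the $p$-torsion of $\pi_1$, which is $\mu_p(F)$ on both sides. Hence it remains a mod $p$ equivalence after applying $\tau_{\ge2}$.

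A map of 2-connective spectra is a mod $p$ equivalence exactly when its fibre has uniquely $p$-divisible homotopy groups. This condition depends only on the underlying map of spaces. Therefore $\operatorname{colim}\tau_{\ge2}gl_1R(D_i)\to\tau_{\ge2}gl_1R$ is a mod $p$ equivalence as well. By the finite case, $\tau_{\ge2}\ell$ is a mod $p$ equivalence for $R$. Its source and target are $p$-complete, so it is an equivalence.

Now $[\Sigma\mathbb Z,R]=0$, because $\mathbb Z$ is $T(1)$-acyclic. Also $[\Sigma^2\mathbb Z,\tau_{\le1}R]=0$. It follows that
$$[\Sigma\mathbb Z,\tau_{\ge2}gl_1R]\cong[\Sigma\mathbb Z,\tau_{\ge2}R]=0,$$
which proves injectivity.

The source $[\Sigma\mathbb Z,\tau_{\ge1}gl_1R]$ and the target $U$ are derived $p$-complete, and hence so is the cokernel. The map $j$ shows that the image contains the image of $D^\times$, which surjects onto $U/p$. So the cokernel is $p$-divisible, and therefore zero. ∎

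Write $s_u\colon\Sigma\mathbb Z\to gl_1R$ for the class corresponding to $u\in U$. It is additive in $u$. By uniqueness, every map of ring spectra $\Phi\colon R\to R'$ satisfies
$$gl_1(\Phi)\circ s_u\simeq s_{\Phi u}.\tag{1}$$

## 4. Kummer covers as Thom spectra

Let $n$ be a power of $p$, and let $\beta\colon\mathbb Z/n\to\Sigma\mathbb Z$ be the Bockstein. For $u\in U$, delooping $s_u\beta$ gives a pointed map $BC_n\to BGL_1R$. This is an action of the cyclic group $C_n$ on the $R$-module $R$.

Let $\mathrm{Th}_n(u)$ be the $T(1)$-localization of the homotopy orbits, with its canonical map $R\to\mathrm{Th}_n(u)$. Since $n\beta=0$, this map depends up to equivalence only on $u$ modulo $nU$.

For $a\in D^\times$, put $D[a^{1/n}]=D[t]/(t^n-a)$. This is a finite étale $D$-algebra, which need not be connected or Galois.

**Proposition 4.1.** *There is an equivalence $\mathrm{Th}_n(a)\simeq R(D[a^{1/n}])$ of spectra under $R$.*

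*Proof.* By Proposition 3.1, $s_a$ is the composite of $a\colon\Sigma\mathbb Z\to\Sigma D^\times$ with $j$. So the action defining $\mathrm{Th}_n(a)$ is obtained by applying $L_{T(1)}K$ to the $D$-linear action of $C_n$ on $\operatorname{Perf}(D)$ classified by
$$BC_n\xrightarrow{\ \beta\ }B^2\mathbb Z\xrightarrow{\ a\ }B^2D^\times.$$

Form the homotopy orbits $\operatorname{Perf}(D)_{hC_n}$ in idempotent-complete stable categories. This category is generated by the image of $D$. The endomorphism ring of that generator is $\bigoplus_{g\in C_n}\operatorname{Hom}(D,gD)$, the twisted group algebra of the displayed class in $H^2(C_n,D^\times)$.

This algebra is $D[t]/(t^n-a^{\pm1})$. The sign depends on conventions and does not affect the isomorphism class. Thus $\operatorname{Perf}(D)_{hC_n}\simeq\operatorname{Perf}(D[a^{1/n}])$, and the canonical functor from $\operatorname{Perf}(D)$ is extension of scalars.

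It remains to apply the descent theorem of Clausen–Mathew–Naumann–Noel in its form for orbits ([CMNN, Theorem C] and its dual; see also [BCSY]). It says that if a finite $p$-group $G$ acts on an idempotent-complete stable category $\mathcal C$ in which $p$ is invertible, then $K(\mathcal C)_{hG}\to K(\mathcal C_{hG})$ is a $T(1)$-equivalence. ∎

**Corollary 4.2.** *Let $\Phi\colon R\to R'$ be a map of ring spectra. Suppose that $a\in D^\times$ and $a'\in D'^\times$ satisfy $\Phi(a)\equiv a'\pmod{nU'}$. Then there is a homotopy commutative square of spectra*
$$\begin{array}{ccc}R&\xrightarrow{\ \Phi\ }&R'\\ \downarrow&&\downarrow\\ R(D[a^{1/n}])&\longrightarrow&R(D'[a'^{1/n}]).\end{array}$$

*Proof.* By (1), $\mathrm{Th}_n(\Phi a)$ is the $T(1)$-local base change of $\mathrm{Th}_n(a)$ along $\Phi$. It is equivalent under $R'$ to $\mathrm{Th}_n(a')$. Now apply Proposition 4.1 on both sides. ∎

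## 5. Detecting local triviality

For $v\in T$, let $\operatorname{loc}_v\colon U\to\widehat{F_v^\times}:=\varprojlim_m F_v^\times/(F_v^\times)^{p^m}$ be the natural map. For $u\in U$ define
$$Z(u)=\{v\in T:\operatorname{loc}_v(u)=0\},\qquad M(u)=\{b\in M: b_v=0\text{ for all }v\in Z(u)\}.$$
The next proposition says that the ring spectrum sees these arithmetic submodules.

**Proposition 5.1.** *Every map of ring spectra $\Phi\colon R\to R'$ satisfies $\Phi(M(u))\subset M'(\Phi u)$ for all $u\in U$.*

*Proof.* Choose $a_m\in D^\times$ with $a_m\equiv u\pmod{p^mU}$, and put $D_m=D[a_m^{1/p^m}]$. For $b\in M$, let $h_m(b)$ be the supremum of the integers $i$ such that the image of $b$ in $\pi_0R(D_m)/\mathrm{tors}$ is divisible by $p^i$. We claim that
$$b\in M(u)\iff h_m(b)\to\infty\ \text{ as }m\to\infty.\tag{2}$$

Let $e_v(m)$ be the least value of $\operatorname{ord}_p[E:F_v]$, where $E$ runs over the field factors of $F_v[t]/(t^{p^m}-a_m)$. By (F2),
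$$h_m(b)=\inf_{v\in T}\big(\operatorname{ord}_p(b_v)+e_v(m)\big).$$
There are three cases for $v$.

* Suppose $\operatorname{loc}_v(u)=0$. Then $a_m$ is a $p^m$-th power in $F_v$, so $e_v(m)=0$ for all $m$.
* Suppose $\operatorname{loc}_v(u)$ has infinite order. Taking the norm of $t^{p^m}=a_m$ from $E$ gives $[E:F_v]\operatorname{loc}_v(u)\in p^m\widehat{F_v^\times}$. The module $\widehat{F_v^\times}$ is finitely generated over $\mathbb Z_p$, so $e_v(m)\to\infty$.
* Suppose $\operatorname{loc}_v(u)$ is nonzero torsion. It is then the class of a root of unity $\xi\ne1$ of $p$-power order, and $a_m\in\xi\,(F_v^\times)^{p^m}$. Every $E$ contains $F_v(\mu_{p^m})$, so again $e_v(m)\to\infty$.

For each $i$, only finitely many $v$ have $\operatorname{ord}_p(b_v)<i$. This proves (2).

Make the same construction for $\Phi u$. Corollary 4.2 gives $h'_m(\Phi b)\ge h_m(b)$ for all $m$, so the proposition follows from (2). ∎

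## 6. Proof of Theorem B

Let $\Phi\colon K(A)\to K(A')$ be a map of ring spectra. For every odd $p$ it induces a map $R\to R'$, also written $\Phi$, which is compatible with $\phi$ on $\pi_1$. Put $V=U[1/p]$, and let $V_v\subset V$ be the kernel of $\operatorname{loc}_v[1/p]$.

A *test group* is a subgroup $\Gamma=\mathcal O_{F,S_1}^\times$, with $S_1\subset S$ finite, such that:

* $S_1\neq\emptyset$ if $S\ne\emptyset$;
* $F_0$ is the smallest subfield containing a power of every element of $\Gamma$;
* $\phi(\Gamma)$ has rank at least 2.

If $\phi(A^\times)$ has rank at least 2, every sufficiently large $S_1$ gives a test group. An odd prime $p$ is *good* for $\Gamma$ if all elements of $\Gamma$ and $\phi(\Gamma)$ are units at all primes above $p$. All but finitely many primes are good.

**Proposition 6.1.** *Let $\Gamma$ be a test group and $p$ a good prime. Let $w$ be a prime of $F'$ with $F'_w=\mathbb Q_p$, and let $\iota'\colon F'\to\mathbb Q_p$ be the corresponding embedding. Then there is a prime $v\mid p$ of $F$ with*
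$$\Phi^{-1}(V'_w)\subset V_v.\tag{3}$$
*Moreover, if $\iota\colon F\to\overline{\mathbb Q}_p$ induces $v$, there is $\gamma\in\overline{\mathbb Q}_p^\times$ with*
$$\log\iota(x)=\gamma\log\iota'(\phi x)\quad\text{for all }x\in\Gamma.\tag{4}$$

*Proof.* Choose $x_0\in\Gamma$ with $\phi x_0$ of infinite order, and let $b=\zeta x_0\in M$. By (F3), the set $Y=\{v:b_v\ne0\}$ is finite, and
$$\operatorname{inv}_w(\Phi b)=\operatorname{inv}_w(\zeta\cdot\phi x_0)=\kappa\log\iota'(\phi x_0)\ne0.$$

Put $W=\Phi^{-1}(V'_w)$. After multiplication by a power of $p$, any element of $W$ is represented by some $u\in U$ with $w\in Z(\Phi u)$. Then $\Phi b\notin M'(\Phi u)$. By Proposition 5.1 we get $b\notin M(u)$, which means that $Z(u)$ meets $Y$.

Hence $W\subset\bigcup_{v\in Y}V_v$. A $\mathbb Q_p$-vector space is not a finite union of proper subspaces, so $W\subset V_v$ for a single $v\in Y$.

Let $f\colon\Gamma\otimes\mathbb Q_p\to\mathbb Q_p$ be the linear extension of $\log\iota'\phi$. Since $\phi(\Gamma)$ consists of units at $w$, we have $\ker f\subset W\subset V_v$. Also, the abelian group $f(\Gamma)$ has the same rank as $\phi(\Gamma)$, which is at least 2.

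Suppose that $v\nmid p$. Then $\operatorname{ord}_v(x_0)\ne0$, because $v\in Y$. So $\operatorname{ord}_v$ is a nonzero functional on $\Gamma\otimes\mathbb Q_p$ that vanishes on $\ker f$. It follows that $f$ is a multiple of $\operatorname{ord}_v$, so $f(\Gamma)$ has rank 1. This is a contradiction.

Therefore $v\mid p$. The linear extension of $\log\iota$ factors through $\operatorname{loc}_v$, so it vanishes on $\ker f$. This gives (4), and $\gamma\neq0$ because $\log\iota(x_0)\ne0$. ∎

**Lemma 6.2.** *Let $\Gamma$ be a test group.*

1. *Suppose that (4) holds with $\gamma\in\mathbb Q^\times$, for a good prime $p$ and some embeddings $\iota,\iota'$ into $\overline{\mathbb Q}_p$. Then $\iota|_{F_0}=\iota'\sigma$ for an embedding $\sigma\colon F_0\to F'$, and $\phi=\gamma^{-1}\sigma$ on $\Gamma_{\mathbb Q}$.*
2. *There is at most one pair $(\sigma,k)$ with $\phi=k\sigma$ on $\Gamma_{\mathbb Q}$.*

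*Proof.* (1) Equation (4) gives $\iota=\gamma\,\iota'\phi$ as maps $\Gamma_{\mathbb Q}\to\overline{\mathbb Q}_p^\times\otimes\mathbb Q$. So the subfield $\iota^{-1}(\iota'F')$ of $F$ contains a power of every element of $\Gamma$. It therefore contains $F_0$, and we take $\sigma=\iota'^{-1}\iota|_{F_0}$.

(2) Suppose that $\phi=k_1\sigma_1=k_2\sigma_2$. Both $\sigma_1F_0$ and $\sigma_2F_0$ are the smallest subfield containing a power of every element of $\phi(\Gamma)$. Thus $\tau=\sigma_2^{-1}\sigma_1$ is an automorphism of $F_0$ that acts on $\Gamma_{\mathbb Q}$ by the scalar $k_2/k_1$. Since $\tau$ has finite order, this scalar is $\pm1$. If it is $1$, then $\tau=1$ by the minimality of $F_0$.

Suppose that it is $-1$. If $S\ne\emptyset$, then $\Gamma$ contains an element of absolute norm different from $1$. This is impossible, because $\tau$ preserves norms. If $S=\emptyset$, then $\tau^2=1$ and the fixed field of $\tau$ has unit rank 0. So $F_0$ has at most two archimedean places, and $\Gamma$ has rank at most 1. This is again impossible. ∎

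**Proof of Theorem B(1).** Take a test group with $\phi(\Gamma)$ of rank at least 3, and a good prime that splits completely in $F'$. Proposition 6.1 gives a relation (4). By (F4), $\gamma$ is rational. Lemma 6.2 gives a unique pair $(\sigma,k)$ with $\phi=k\sigma$ on $\Gamma_{\mathbb Q}$. By uniqueness, the pair does not change when $\Gamma$ is enlarged. These groups exhaust $A^\times$. ∎

**Lemma 6.3.** *Suppose that $\Phi$ is an equivalence, and that $\phi=k\sigma$ on $A^\times_{\mathbb Q}$ for an embedding $\sigma\colon F_0\to F'$. Let $\Gamma$ be a test group. If $F_0\ne F$, assume also that all constants $\gamma$ given by Proposition 6.1 for $\Gamma$ are rational. Then $k=\pm1$, and $\sigma$ extends to an isomorphism $F\to F'$ carrying $A$ onto $A'$.*

*Proof.* Since $\phi$ is bijective, $\sigma F_0=F'_0$. By Borel's theorem, $K_3(A)$ and $K_5(A)$ have ranks $r_2$ and $r_1+r_2$, where $(r_1,r_2)$ is the signature of $F$. Hence $F$ and $F'$ have the same signature and degree. If $F_0=F$, it follows that $\sigma$ is an isomorphism $F\to F'$.

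Otherwise $F/F_0$ and $F'/F_0'$ are both quadratic. Let $p$ be good, and let $\mathfrak p$ be a prime of $F_0$ with completion $\mathbb Q_p$. Suppose that $\sigma\mathfrak p$ splits in $F'$, into $w_1$ and $w_2$. We show that $\mathfrak p$ splits in $F$.

Let $v_1,v_2$ be the primes that Proposition 6.1 attaches to $w_1,w_2$. By both parts of Lemma 6.2, they lie above $\mathfrak p$.

The subspace $V'_{w_i}$ has codimension at most 2, since $\widehat{\mathbb Q_p^\times}$ has rank 2. The subspace $V_{v_i}$ has codimension at least 2, since $p$ and any non-torsion $x\in\Gamma$ have independent localizations. As $\Phi$ is bijective on $V$, (3) forces
$$\Phi(V_{v_i})=V'_{w_i}.$$

Choose $\pi\in F'^\times$ whose divisor is a positive multiple of $w_2$. Both $\pi$ and $\phi x$ are non-torsion units at $w_1$. So for a suitable $c\in\mathbb Q_p$, the element $[\pi]-c[\phi x]$ of $V'$ lies in $V'_{w_1}$. It has nonzero valuation at $w_2$, so it does not lie in $V'_{w_2}$. Hence $v_1\ne v_2$, and $\mathfrak p$ splits in $F$.

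The primes $\mathfrak p$ of degree one over good primes have density one. By Chebotarev's theorem, $\sigma$ therefore extends to an isomorphism of the two quadratic extensions.

In both cases we have an isomorphism $\sigma\colon F\to F'$ with $\sigma(A^\times_{\mathbb Q})=A'^\times_{\mathbb Q}$. By finiteness of the class group, $S$ is the set of primes whose valuation is nonzero on $A^\times_{\mathbb Q}$. Thus $\sigma A=A'$.

Finally, $\sigma^{-1}\phi$ is an automorphism of the nonzero free abelian group $A^\times/\mathrm{tors}$, and it equals multiplication by $k$. So $k=\pm1$. ∎

**Proof of Theorem B(2).** Take a test group with $\phi(\Gamma)$ of rank at least 3. All constants $\gamma$ are rational by (F4), so Lemma 6.3 applies. ∎

## 7. Proof of Theorem A

Let $\Phi\colon K(A)\to K(A')$ be an equivalence. By Theorem B we may assume that
$$\operatorname{rank}A^\times=r_1+r_2-1+|S|\le2.$$
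Then $[F:\mathbb Q]\le6$. As in Lemma 6.3 the signatures agree, and so $|S|=|S'|$.

**Step 1: the fields are isomorphic.** By (F2), $\pi_0R$ has $\mathbb Z_p$-rank $|T|$. Hence almost every rational prime has the same number of prime factors in $F$ as in $F'$. By Stuart–Perlis [SP], this implies $\zeta_F=\zeta_{F'}$. By Perlis [Pe], fields of degree at most 6 with the same zeta function are isomorphic.

This settles the case $S=\emptyset$. From now on we take $F'=F$ and $S\ne\emptyset$.

**Step 2: the residue characteristics agree.** For $i\geq1$, Soulé's theorem [We, V.6.8] gives an exact sequence
$$0\to K_{2i}(\mathcal O_F)\to K_{2i}(A)\to\bigoplus_{v\in S}\mathbb Z/(q_v^i-1)\to0$$
of finite groups. So $\prod_{v\in S}(q_v^i-1)=\prod_{v\in S'}(q_v^i-1)$ for all $i$. Taking $i$-th roots and letting $i\to\infty$ gives $\prod_Sq_v=\prod_{S'}q_v$. Thus $S$ and $S'$ lie over the same set $\Sigma$ of rational primes.

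If $S$ contains every prime over $\Sigma$, then $S'\subset S$, and so $S'=S$. We may therefore assume:

$(*)$ $S$ omits some prime over $\Sigma$.

In particular $F\ne\mathbb Q$. If $A^\times$ has rank 1, then $F$ is imaginary quadratic and $S,S'$ are singletons over the same rational prime. They are conjugate, and we are done. It remains to treat the case in which $\Gamma=A^\times$ has rank 2. This $\Gamma$ is a test group.

**Step 3: matching all primes of $T$.** Let $N$ be the Galois closure of $F$. Choose an odd prime $p\notin\Sigma$ that splits completely in $N$. Then $p$ is good, and $|T|=|T'|\ge3$.

For each $v\in T$ there is $u\in U$ with $Z(u)=\{v\}$. To construct it, choose for each $t\in T$ an element $\pi_t$ whose divisor is a positive multiple of $t$. It suffices to find nonzero coefficients $a_t\in\mathbb Z_p$ such that $u=\sum_{t\ne v}a_t[\pi_t]$ has $\operatorname{loc}_v(u)=0$.

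* If $v\nmid p$, take every $a_t=q_v-1$.
* If $v\mid p$, solve $\sum_{t\ne v}a_t\lambda_v(\pi_t)=0$. This is possible with all $a_t\neq0$, because there are at least two terms and every $\lambda_v(\pi_t)$ is nonzero.

Proposition 5.1, applied to $\Phi$ and $\Phi^{-1}$, gives $\Phi(\ker\operatorname{inv}_v)=M'(\Phi u)$. So $M'(\Phi u)$ has corank 1. Any two local invariants are linearly independent, because $|T'|\ge3$. Hence $Z(\Phi u)$ consists of a single prime $v'$, and
$$\operatorname{inv}_{v'}\circ\,\Phi=c_v\operatorname{inv}_v\quad\text{for some }c_v\in\mathbb Q_p^\times.$$

The map $v\mapsto v'$ is injective, by the same independence on $M$, and hence bijective. Up to scalars, the only linear relation among the local invariants is that their sum is zero. So all $c_v$ equal one constant $c$. Evaluating on $\zeta x$ and using (F3), we obtain
$$\lambda_{v'}(\phi x)=c\,\lambda_v(x)\qquad(x\in\Gamma,\ v\in T).\tag{5}$$
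If $v\mid p$, then $\lambda_v(\Gamma)$ has rank 2, which forces $v'\mid p$.

**Step 4: $c$ is rational.** The Galois conjugates of $\Gamma_{\mathbb Q}$ span a subspace of $N^\times_{\mathbb Q}$ of dimension at least 3. Otherwise $\Gamma_{\mathbb Q}$ would be Galois stable. Then the set of primes of $N$ above $S$ would be Galois stable too, contrary to $(*)$.

Therefore the numbers $\lambda_v(x)$, for $v\mid p$ and $x\in\Gamma$, span a subspace of $\mathcal L$ of dimension at least 3. By (5) and (F4), $c\in\mathbb Q$. Applying Lemma 6.2(1) to (5) at one prime $v\mid p$ gives $\phi=c\sigma$ for an embedding $\sigma\colon F_0\to F'$.

**Step 5: conclusion.** If $F_0=F$, Lemma 6.3 finishes the proof.

Otherwise $F$ is a CM field with $r_2\le2$, and no prime of $S$ is split over $F_0=F^+$. Condition $(*)$ excludes $F_0=\mathbb Q$. So $F_0$ is real quadratic; let $\varepsilon$ be a fundamental unit. Any relation (4), at any good prime, gives
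$$\log\iota(\varepsilon)=\gamma c\,\log\iota'\sigma(\varepsilon).$$
The two logarithms are nonzero and agree up to sign, because $\varepsilon$ has norm $\pm1$. Thus $\gamma=\pm1/c$ is rational, and Lemma 6.3 applies again. ∎

## 8. Proof of Proposition C

We adapt Prasad's construction [Pr]. By Scott [Sc], the group $G=\mathrm{PSL}_2(\mathbb F_{29})$ has non-conjugate subgroups $H,H'$ with $\mathbb Z[G/H]\cong\mathbb Z[G/H']$ as $G$-modules. There is a Galois extension $N/\mathbb Q$ with group $G$ [Zy].

Let $d=|G|$. By weak approximation and Krasner's lemma, there is a number field $k$ of degree $d$ with two properties:

* its Galois closure $\tilde k$ has group $S_d$;
* above each prime ramified in $N$, every completion of $k$ is isomorphic to the completion of $N$.

Then $kN/k$ is unramified at all finite primes. The simple group $G$ is not a quotient of $S_d$, so $\operatorname{Gal}(\tilde kN/\mathbb Q)=S_d\times G$. Put $F=kN^H$ and $F'=kN^{H'}$. These fields are not isomorphic, since $S_{d-1}\times H$ and $S_{d-1}\times H'$ are not conjugate.

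For a finite $G$-set $X$, let $\mathcal O_X$ be the corresponding finite étale $\mathcal O_k$-algebra. Tensoring with bimodules sends each class in $K_0(\mathcal O_Y\otimes_{\mathcal O_k}\mathcal O_X)$ to a $K(\mathcal O_k)$-linear map $K(\mathcal O_X)\to K(\mathcal O_Y)$, compatibly with composition. Taking ranks on connected components gives a surjection
$$K_0(\mathcal O_Y\otimes_{\mathcal O_k}\mathcal O_X)\to\operatorname{Hom}_G(\mathbb Z[X],\mathbb Z[Y]),$$
which also respects composition. Any two composable elements of the kernels compose to zero, because on a Dedekind scheme the product of two rank-zero classes vanishes.

Consequently an isomorphism $\mathbb Z[G/H]\cong\mathbb Z[G/H']$ lifts to an invertible bimodule class. This class induces the required equivalence $K(\mathcal O_F)\simeq K(\mathcal O_{F'})$. ∎
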